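# Rigid irregular connections come from exponential integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible cohomologically rigid $G$-connection on a complex curve occurs in twisted Gauss–Manin connections. Here $G$ is any reductive group and the singularities may be arbitrarily irregular. This is the irregular form of Simpson's motivicity conjecture on curves. We deduce it from a more general theorem on isolated points of cohomology jump loci.

## 1. Introduction

Let $X$ be a smooth projective complex curve and $j:U\to X$ a dense open subset. A *connection* is an algebraic vector bundle with connection on $U$, with no condition at infinity. Put $H^1_{\rm mid}(M)=H^1(X,j_{!*}M)$. A $G$-connection $\sigma$ is *cohomologically rigid* if $H^1_{\rm mid}(\operatorname{ad}\sigma)=0$.

An *elementary connection* on a smooth variety $Z$ is
$$\mathcal L=\Big(\mathcal O_Z,\ d+df+\sum\alpha_i\,dg_i/g_i\Big),\qquad f\in\mathcal O(Z),\quad g_i\in\mathcal O(Z)^\times,\quad\alpha_i\in\mathbb C.$$
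For $\pi:Z\to U$, the twisted Gauss–Manin modules $\mathcal H^r\pi_*\mathcal L$ are the differential equations of the fibre integrals $\int e^f\prod g_i^{\alpha_i}\,\omega$.

At each point of $X\setminus U$, after a ramified cover, a connection $M$ is formally an iterated extension of rank one connections $e^{q(1/w)}w^\alpha$. Let $\Lambda(M)\subset\mathbb C$ be the $\mathbb Q$-span of $1$ and all these exponents $\alpha$. Let $\mathfrak g_M\subset\operatorname{End}M$ be the subconnection given by the Lie algebra of the differential Galois group.

**Theorem 1.** *Let $M$ be a semisimple connection with $H^1_{\rm mid}(\mathfrak g_M)=0$. Every irreducible summand of $M$ is a subquotient of some $\mathcal H^r\pi_*\mathcal L$, with $\mathcal L$ elementary and all $\alpha_i\in\Lambda(M)$. If $\Lambda(M)=\mathbb Q$, one can take all $\alpha_i=0$. If $M$ is regular singular, one can take $f=0$.*

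**Corollary 2.** *Let $G$ be reductive, possibly disconnected. Let $\sigma$ be a cohomologically rigid $G$-connection with reductive differential Galois group, for example an irreducible one. Then the conclusion of Theorem 1 holds for $\sigma_V$, for every representation $V$ of $G$.*

Indeed, $\mathfrak g_{\sigma_V}$ is a subquotient, hence a summand, of $\operatorname{ad}\sigma$. If $G$ is connected and the abelianization of $\sigma$ has finite order, it suffices to assume the vanishing for the derived Lie algebra.

### Previous results

* For $GL_n$ and regular singularities, this is due to Katz [K]. His algorithm was extended to irregular connections by Deligne and Arinkin [A]. Sabbah [S] deduced the exponential-geometric origin of quasi-unipotent rigid irreducible $GL_n$-connections. The algorithm does not apply to general $G$, since $\sigma_V$ is rarely rigid for $GL(V)$.
* For connected reductive $G$ and regular quasi-unipotent singularities, it is the theorem of Færgeman [F]. His proof uses tamely ramified local geometric Langlands, including results announced there as forthcoming.
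* For irregular connections and other groups, the results I know concern particular families. Zhu [Z] identified the Frenkel–Gross connection [FG] with the Kloosterman connection of [HNY]. There are related results for $G_2$-connections [J], hypergeometric connections [KXY], $\theta$-connections [CY] and Airy connections [Y]. See [JY] for further rigid examples and [XY] for recent arithmetic applications.

Theorem 1 is new in allowing all groups and all formal types at once. It also gives an independent proof of the regular case. It is an existence theorem on curves: it does not identify a particular automorphic datum, and it says nothing about higher-dimensional bases.

### Method

As in [F], we apply Hecke functors to a delta sheaf and split off the part belonging to $\sigma$. The obstacle in the irregular case is to impose the local conditions without a local Langlands correspondence. The new idea is to impose them globally. The formal types, and the $G$-structure itself, are detected by jumps of de Rham cohomology. Schur functors turn these jumps into supports of geometrically defined Hecke operators for $GL_n$. This reduces Theorem 1 to Theorem 3 below, which does not mention rigidity.

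The automorphic input is Theorem 8. It is modelled on Beilinson–Drinfeld's construction [BD], on its version with level structure in [Z], and on the generation arguments of [G] and [F]. We prove it directly in §6.

## 2. A criterion in terms of jump loci

Fix a $\mathbb Q$-subspace $\Lambda\subset\mathbb C$ containing $1$, and allow only elementary connections with $\alpha_i\in\Lambda$. In the regular singular case, also require $f=0$. All arguments apply to both variants.

For a variety $Y$, let $\mathcal M(Y)\subset D^b_{\rm hol}(Y)$ be the smallest triangulated subcategory that is closed under summands and contains all $\pi_*\mathcal L$. These categories are stable under $*$-pushforward and external products. They are stable under $!$-pullback by base change and stratification into smooth varieties, and therefore under $\otimes^!$. A simple constituent of an object of $\mathcal M(Y)$ is a constituent of a single $\pi_*\mathcal L$.

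From now on, except at the end of §3, let
$$U=\mathbb P^1\setminus S,\qquad \infty\in S,\qquad |S|\ge3,\qquad n\ge2.$$
Let $z$ be the coordinate and $\mathcal D=\mathcal O(U)\langle\partial\rangle$. We identify left and right modules by $\partial\mapsto-\partial$, and regard connections as right modules.

The letter $F$ denotes an extension field of $\mathbb C$. For a connection $M$ on $U_F$ relative to $F$, write $R\Gamma(M)$ for its de Rham complex, in degrees $0$ and $1$. Write $h^i(M)$ for the dimensions of its cohomology. These are bounded in terms of the rank and slopes of $M$, by Deligne's index formula [D1].

### Tests

A *test of degree $k$* is a complex $K$ of left modules over $\mathcal D_k=\mathcal D^{\otimes k}\rtimes S_k$. Its *value* at a connection $\tau$ over $F$ is the complex of $F$-vector spaces
$$K(\tau)=\tau^{\boxtimes k}\otimes^L_{\mathcal D_k}K.$$
We call $K$ an *$\mathcal M$-test* if its underlying complex on $U^k$ lies in $\mathcal M(U^k)$.

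The product $K*K'=\operatorname{Ind}_{S_k\times S_{k'}}^{S_{k+k'}}(K\boxtimes K')$ is symmetric monoidal, and evaluation at $\tau$ is an exact symmetric monoidal functor. In particular, evaluation commutes with Schur functors. The $\mathcal M$-tests are stable under products, cones and Schur functors.

We use two examples.

* For $x\in U(\mathbb C)$, the test $\delta_x=\mathcal D/\mathcal D(z-x)$ has value $\tau_x$. Put $\mathrm{Det}_x=\Lambda^n\delta_x$.
* Let $\mathcal E\in\mathcal M(U)$ be a connection and $\mathbb S$ a tensor product of Schur functors, of total degree $a$. Then $\tau\mapsto R\Gamma(\mathbb S(\tau)\otimes\mathcal E)$ is given by an $\mathcal M$-test. To construct it, push $\mathcal E[-1]$ along the diagonal $U\to U^a$, induce from the trivial group to $S_a$, and take a summand. By Schur–Weyl duality, $GL_n$-equivariant maps between such functors give morphisms of tests.

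A connection $\sigma$ over $\mathbb C$ is *isolated* in a class $\mathcal Z$ of connections if the following holds. Let $\mathfrak o\supset\mathbb C$ be a discrete valuation ring with fraction field $F$ and residue field $\kappa$. If a relative connection on $U_{\mathfrak o}$ has special fibre $\sigma_\kappa$ and generic fibre $\tau\in\mathcal Z$, then $\tau\simeq\sigma_F$.

### The criterion

Fix an irreducible connection
$$\sigma=\mathcal D/L_\sigma\mathcal D,\qquad L_\sigma=\partial^n+\sum_{i=1}^n f_i\,\partial^{n-i},\qquad f_i\in\mathcal O(U).$$
Any irreducible connection of rank $n$ has this form after shrinking $U$. Choose an even integer $m\ge2$ such that
$$f_i\in H^0(\mathbb P^1,\mathcal O(iD')),\qquad\text{where } D=mS,\quad D'=D-2\infty.$$
Let $\mathrm{Conn}_m$ be the class of rank $n$ connections, over all fields $F$, with all slopes at most $m$. It contains $\sigma$.

**Theorem 3.** *Let $K$ be an $\mathcal M$-test with $K(\sigma)\ne0$. If $\sigma$ is isolated in $\{\tau\in\mathrm{Conn}_m:K(\tau)\neq0\}$, then $\sigma$ is a constituent of an object of $\mathcal M(U)$.*

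Call a test $C$ *bounded* if $\dim H^*C(\tau)$ is bounded on $\mathrm{Conn}_m$. For a complex $V$, put $e(V)=\sum_i\dim H^{2i}V$.

**Corollary 4.** *Let $C_1,\dots,C_r$ be bounded $\mathcal M$-tests. If $\sigma$ is isolated in the jump locus*
$$\{\tau\in\mathrm{Conn}_m:\ e(C_i(\tau))\ge e(C_i(\sigma))\text{ for all }i\},$$
*then $\sigma$ is a constituent of an object of $\mathcal M(U)$.*

*Proof.* A Schur functor $\mathbb S_\mu$ is nonzero on a super vector space of dimension $(p|q)$ exactly when $\mu_{p+1}\le q$ ([BR], [D2, §1]). Choose $b$ larger than all the bounds. Let $\mu^{(i)}$ have $e(C_i(\sigma))$ rows of length $b$. The product of the tests $\mathbb S_{\mu^{(i)}}(C_i)$ is then nonzero exactly on the jump locus. Apply Theorem 3. ∎

## 3. Theorem 1 follows from Corollary 4

Write $M_s$ for the restriction of $M$ to the punctured formal disc at $s$. We use the following standard facts (see [BE], [FG], [A]). We have $h^1(M_s)=h^0(M_s)$, and there is an exact sequence
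$$0\to H^1_{\rm mid}(M)\to H^1(M)\to\bigoplus_{s\in S}H^1(M_s)\to H^0(M^\vee)^*\to0.\tag{1}$$
The space $H^1_{\rm mid}(M)$ is the image of $H^1_c(M)=H^1(M^\vee)^*$ in $H^1(M)$. By Poincaré duality, its dimension is the rank of the tensor
$$u_M\in H^1(M)\otimes H^1(M^\vee)=H^2(U^2,M\boxtimes M^\vee)$$
obtained from $\mathrm{id}_M$ by the Gysin map of the diagonal. A tensor $u\in V\otimes V'$ has rank at least $r$ exactly when $\wedge^ru\in\Lambda^rV\otimes\Lambda^rV'$ is nonzero.

**Lemma 5.** *Let $\mathcal N$ be a connection over a discrete valuation ring, with generic fibre $M$ and special fibre $M_0$. If $h^0(M_0)=h^0(M_0^\vee)=0$, then $h^1_{\rm mid}(M)\ge h^1_{\rm mid}(M_0)$.*

*Proof.* The modules $H^1(\mathcal N)$ and $H^1(\mathcal N^\vee)$ are cokernels, so they commute with base change. By hypothesis they are torsion-free, hence flat. Thus $\wedge^ru_{\mathcal N}$ lies in a flat module. If it is nonzero on the special fibre, it is nonzero on the generic fibre. ∎

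Put $\mathfrak d(\tau)=\det\tau\otimes(\det\sigma)^{-1}$ and $\tau^*=\Lambda^{n-1}\tau\otimes(\det\sigma)^{-1}$. In this section we assume $\Lambda(\sigma)\subset\Lambda$, and in the regular variant that $\sigma$ is regular. Then $(\det\sigma)^{\pm1}$ is an allowed elementary connection, by partial fractions.

**Lemma 6.** *Let $M(\tau)$ be either $\tau\otimes\mathcal E$, with $\mathcal E,\mathcal E^\vee\in\mathcal M(U)$ connections, or the traceless endomorphisms $\operatorname{End}^0\tau$. Call $\tau$ good if $\mathfrak d(\tau)$ is trivial and $h^0(M(\tau))=h^0(M(\tau)^\vee)=0$. There is a bounded $\mathcal M$-test $C$ such that, whenever $\sigma$ and $\tau$ are good,*
$$e(C(\tau))\ge e(C(\sigma))\iff h^1_{\rm mid}(M(\tau))\le h^1_{\rm mid}(M(\sigma)).$$

*Proof.* In the first case put $M'(\tau)=\tau^*\otimes\mathcal E^\vee$ and $c=1$. In the second, realize $M(\tau)=M'(\tau)$ as the traceless summand of $\tau\otimes\tau^*$ and put $c=2$. The coevaluation $\mathfrak d^{c}\to M\otimes M'$ and the Gysin morphism of the diagonal in $U^2$ give a morphism of $\mathcal M$-tests with values
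$$R\Gamma(\mathfrak d(\tau)^c)\longrightarrow R\Gamma(M(\tau))[1]\otimes R\Gamma(M'(\tau))[1].$$
Let $r=h^1_{\rm mid}(M(\sigma))+1$. Take the $r$-th power of this morphism, project the target to $\Lambda^r\otimes\Lambda^r$, and let $C$ be the fibre.

For good $\tau$, the source has Betti numbers independent of $\tau$, and its $H^0$ is a line. The target is concentrated in degree $0$, and the image of that line is spanned by $\wedge^ru_{M(\tau)}$. So $e(C(\tau))$ equals a constant if $\wedge^ru_{M(\tau)}=0$, and is one less otherwise. ∎

**Proposition 7.** *If $H^1_{\rm mid}(\mathfrak g_\sigma)=0$, then $\sigma$ satisfies the hypothesis of Corollary 4.*

*Proof.* **Choice of tests.** The image $\bar{\mathfrak g}$ of $\mathfrak g_\sigma$ in $\operatorname{End}^0\sigma$ is a summand of $\mathfrak g_\sigma$, so $H^1_{\rm mid}(\bar{\mathfrak g})=0$. A reductive subgroup of $GL_n$ is the stabilizer of its invariant tensors. Apply this to the product of the Galois group and the scalars. We obtain $a$ such that $\bar{\mathfrak g}$ is the annihilator of $H^0((\operatorname{End}\sigma)^{\otimes a})$ in $\operatorname{End}^0\sigma$.

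Let $s\in S$ and let $W$ be a simple constituent of $\sigma_s$. By Levelt–Turrittin, $W$ is the pushforward of some $e^{q(1/w)}w^\beta$ along $t=w^r$. Take for $t$ a global coordinate with its zero at $s$ and its pole in $S$. The same formula then extends $W$ to $U$. Let $J$ be the unipotent connection in $t$ with one Jordan block of size $n$. Choose $v\in\mathcal O(U)^\times$ of order zero at $s$ and of nonzero order at every other point of $S$. For $\alpha\in\mathbb Q/\mathbb Z$, put
$$\mathcal E_\alpha=W^\vee\otimes J\otimes v^\alpha.$$
This connection and its dual lie in $\mathcal M(U)$. For $\tau$ of rank $n$ over an algebraically closed field,
$$h^0((\tau\otimes\mathcal E_\alpha)_s)=\text{the multiplicity of $W$ in }\tau_s.\tag{2}$$

Call $\alpha$ *bad for $\tau$* if $(\tau\otimes\mathcal E_\alpha)_{s'}$ has a trivial constituent for some $s'\ne s$. The number of bad $\alpha$ is bounded independently of $\tau$. For each pair $(s,W)$, fix a finite set of values of $\alpha$ whose size exceeds twice this bound.

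We use the following bounded tests:

1. $R\Gamma(\mathfrak d(\tau))$;
2. $R\Gamma((\tau\otimes\tau^*)^{\otimes a})$;
3. the test of Lemma 6 for $\operatorname{End}^0\tau$;
4. for all chosen $(s,W,\alpha)$, the test $R\Gamma(\tau\otimes\mathcal E_\alpha)[1]$ and the test of Lemma 6 for $\tau\otimes\mathcal E_\alpha$.

Let $\mathcal T$ be a family over $\mathfrak o$ with special fibre $\sigma_\kappa$, whose generic fibre $\tau$ lies in the resulting jump locus. Subconnections specialize, so $\tau$ is geometrically irreducible. Hence all its tensor constructions are semisimple. Test 1 gives $\det\tau\simeq\det\sigma_F$, so $\tau^*\simeq\tau^\vee$.

**Step 1: the formal types of $\tau_{\bar F}$ are defined over $\mathbb C$.** For each $(s,W)$, some chosen $\alpha$ is bad for neither $\sigma$ nor $\tau$. For this $\alpha$, both connections are good in the sense of Lemma 6. By (1) and (2), the multiplicity of $W$ in $\tau_s$ is
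$$h^1(\tau\otimes\mathcal E_\alpha)-h^1_{\rm mid}(\tau\otimes\mathcal E_\alpha),$$
and likewise for $\sigma$. By the tests in item 4, this multiplicity is at least that of $W$ in $\sigma_s$. As the ranks agree, $\tau_s$ and $\sigma_s$ have the same constituents. So over $\bar F$, the connection $\tau_s$ is a sum of such $W$'s tensored with unipotent Jordan blocks. It is therefore the scalar extension of a connection $\rho_s$ over $\mathbb C((t))$.

**Step 2: $\tau$ inherits rigidity.** The module $I=H^0((\operatorname{End}\mathcal T)^{\otimes a})$ is finite free over $\mathfrak o$. Its reduction injects into $H^0((\operatorname{End}\sigma_\kappa)^{\otimes a})$, and by test 2 this injection is bijective.

Let $\mathfrak h\subset\operatorname{End}^0\mathcal T$ be the annihilator of $I$, and put $\mathfrak m=\operatorname{End}^0\mathcal T/\mathfrak h$. The module $\mathfrak m$ is $\mathfrak o$-flat and its fibres carry connections, so it is locally free. We have $\mathfrak h_\kappa\subset\bar{\mathfrak g}_\kappa$, so $h^1_{\rm mid}(\mathfrak h_\kappa)=0$.

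Neither $\operatorname{End}^0\sigma$ nor $\operatorname{End}^0\tau$ has a trivial summand. Semisimplicity, test 3 and Lemma 5 therefore give
$$h^1_{\rm mid}(\mathfrak h_F)=h^1_{\rm mid}(\operatorname{End}^0\tau)-h^1_{\rm mid}(\mathfrak m_F)\le h^1_{\rm mid}(\operatorname{End}^0\sigma)-h^1_{\rm mid}(\mathfrak m_\kappa)=0.$$

**Step 3: $\tau_{\bar F}$ is defined over $\mathbb C$.** Work over $\bar F$. Trivialize the bundle and write $\nabla=\partial+A$. Let $\delta$ be a $\mathbb C$-derivation of $\bar F$, and consider the class $[\delta A]\in H^1(\operatorname{End}\tau)$.

By Step 1, $\delta$ acts coefficientwise on $\tau_s=\rho_s\otimes\bar F((t))$, by an operator $\delta_s$ commuting with $\nabla$. So $[\delta A]$ is locally trivial. It thus lies in $H^1_{\rm mid}(\operatorname{End}\tau)=H^1_{\rm mid}(\operatorname{End}^0\tau)$.

Applying $\delta$ to $\nabla i=0$, for $i\in I$, shows that $[\delta A]$ maps to zero in $H^1(\operatorname{Hom}(I,(\operatorname{End}\tau)^{\otimes a}))$. By semisimplicity, it lies in $H^1_{\rm mid}(\mathfrak h_{\bar F})=0$. Hence $\delta A=\nabla b$ for some matrix $b$ on $U_{\bar F}$, and $\delta+b$ commutes with $\nabla$.

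Choose a lattice in each $\rho_s$ that is stable under the finite-dimensional algebra of horizontal endomorphisms. The difference $\delta+b-\delta_s$ is a horizontal endomorphism of $\tau_s$. So $\delta+b$ preserves the induced lattice in $\tau_s$.

These lattices extend $\tau$ to a bundle on $\mathbb P^1_{\bar F}$, which we identify with $\bigoplus\mathcal O(a_i)$. Use this identification as our trivialization. Then $A$ is an $\bar F$-point of a finite-dimensional complex affine space $Y$ of connections with bounded poles. For every $\delta$, the matrix $b$ lies in the Lie algebra of the connected group $\mathcal G=\operatorname{Aut}(\bigoplus\mathcal O(a_i))$. Thus $\delta A$ is tangent to the $\mathcal G$-orbit of $A$.

Let $T\subset Y$ be the Zariski closure of $A$ over $\mathbb C$. Its tangent space at $A$ is spanned by the vectors $\delta A$. By generic smoothness, $\dim\overline{\mathcal GT}=\dim\mathcal GA$. The orbits of $A$ and of a general complex point of $T$ are then both open in the irreducible variety $\overline{\mathcal GT}$, so they coincide. Hence $\tau_{\bar F}\simeq\tau_0\otimes\bar F$ for a connection $\tau_0$ over $\mathbb C$.

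**Step 4: conclusion.** Horizontal homomorphisms commute with field extension, so $\tau\simeq\tau_{0,F}$. Rescale this isomorphism to a map $\tau_{0,\mathfrak o}\to\mathcal T$ that is nonzero on the special fibre. Irreducibility gives $\tau_0\simeq\sigma$. ∎

*Proof of Theorem 1.* Take $\Lambda=\Lambda(M)$. We may shrink $U$, since pushforward along an open immersion of curves is exact. Choose a finite map $\nu:X\to\mathbb P^1$, and shrink $U$ so that it is finite étale over its image.

The connection $\nu_*M$ is semisimple, has exponents in $\Lambda$, and is regular if $M$ is. Passing to a Galois closure shows that $\mathfrak g_{\nu_*M}\subset\nu_*\mathfrak g_M$. Hence every irreducible summand $\sigma$ of $\nu_*M$ satisfies $H^1_{\rm mid}(\mathfrak g_\sigma)=0$.

If $\sigma$ has rank one, it is elementary. Otherwise, after further shrinking, Proposition 7 and Corollary 4 apply. Since $M\subset\nu^*\nu_*M$, the theorem follows by pullback. Finally, rational exponents $\alpha_i$ are removed by passing to a finite étale cover of $Z$. ∎

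## 4. Hecke functors

Let $\mathcal B_d$ be the smooth stack of vector bundles of rank $n$ and degree $d$ on $\mathbb P^1$, trivialized over $D$. Let $\mathrm{Dmod}(\mathcal B_d)$ be its unbounded derived category of right D-modules [DG]. We push forward only along schematic quasi-compact maps. A *localizing* subcategory is a triangulated subcategory closed under direct sums.

Let $\mathrm{Hk}$ classify inclusions $E'\subset E$, with $E\in\mathcal B_{d+1}$ and with $E/E'$ of length one, supported at a point $x\in U$. There are maps
$$\mathcal B_d\xleftarrow{\ q\ }\mathrm{Hk}\xrightarrow{\ p\ }\mathcal B_{d+1}\times U.$$
Both $p$ and $(q,x)$ are $\mathbb P^{n-1}$-bundles. Put $\mathsf H=p_*q^![-n]$. Its iterates are functors
$$\mathsf H^k:\mathrm{Dmod}(\mathcal B_d)\to\mathrm{Dmod}(\mathcal B_{d+k}\times U^k).$$

We recall the standard consequence of Springer theory ([L], [FGV]); the level structure plays no role in it. The functor $\mathsf H^k$ takes values in $S_k$-equivariant objects, compatibly with composition. Over distinct points, this structure comes, up to the sign character, from reordering the modifications. For a test $K$ of degree $k$ we can therefore set
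$$K\star A=\mathsf H^k(A)\otimes^L_{\mathcal D_k}K,\qquad\text{so that}\qquad(K*K')\star A\simeq K\star(K'\star A).$$
The sign can be normalized so that
$$\mathrm{Det}_x\star(-)\text{ is an equivalence},\qquad(\Lambda^k\delta_x)\star(-)=0\quad(k>n).\tag{3}$$
Indeed, the sign summand of the Springer sheaf is supported on the zero nilpotent orbit. For $k=n$ this is the modification $E'\subset E'(x)$, and for $k>n$ no such modification exists. In particular, $\mathsf H$ is conservative.

**Definition.** Let $\tau$ be a connection over an algebraically closed field $F$. An object $A\in\mathrm{Dmod}(\mathcal B_d)$ is a *$\tau$-object* if there is an integer $l$ with the following property. For every $k\ge0$, the equivariant object $\mathsf H^k(A)$ is an iterated extension of at most $l$ objects of the form $A'\boxtimes_F\tau^{\boxtimes k}$. Here $A'\in\mathrm{Dmod}(\mathcal B_{d+k,F})$ has trivial $S_k$-action, and scalars are restricted to $\mathbb C$.

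If $A$ is a $\tau$-object, then so is $K\star A$. Moreover $K\star A=0$ whenever $K(\tau)=0$.

For $E\in\mathcal B_0(\mathbb C)$, let $\delta_E$ be the $*$-pushforward of $\mathbb C$ along $E:\operatorname{Spec}\mathbb C\to\mathcal B_0$. Let $\lambda$ be the line bundle with fibre $\det R\Gamma(\mathbb P^1,E)$ at $E$. Let $\operatorname{ind}$ denote induction from quasi-coherent sheaves to D-modules.

**Theorem 8.**

(a) *Every $\delta_E$ lies in the localizing subcategory generated by the $\tau$-objects with $\tau\in\mathrm{Conn}_m$.*

(b) *There are nonzero objects $B_k\in\mathrm{Dmod}(\mathcal B_k)$ and equivariant isomorphisms $\mathsf H^k(B_0)\simeq B_k\boxtimes\sigma^{\boxtimes k}$ for all $k\ge0$. The object $B_0$ is a finite iterated extension of shifts of $\operatorname{ind}(\lambda^n)$.*

## 5. Proof of Theorem 3, assuming Theorem 8

**Lemma 9.** *Let $P\to\mathrm{Det}_x^{*b}$ be a morphism of tests whose value at a rank $n$ connection $\tau$ is nonzero. Let $\mathcal C$ be a localizing subcategory generated by $\tau'$-objects, for connections $\tau'$ with $P(\tau')=0$. Then $R\mathrm{Hom}(A,A')=0$ for every $\tau$-object $A$ and every $A'\in\mathcal C$.*

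*Proof.* Let $\eta:\mathrm{Det}_x^{*b}\to J$ be the map to the cone. Since $\mathrm{Det}_x^{*b}(\tau)$ is a line, $\eta(\tau)=0$. Let $l$ be as in the definition of a $\tau$-object, for $A$.

The morphism $\eta^{*l}$ is a composite of $l$ morphisms of tests, each of which vanishes at $\tau$. If $l$ natural transformations of exact functors vanish on all the pieces of an $l$-step extension, their composite vanishes on the extension. Hence $\eta^{*l}\star A=0$.

On the other hand, $\eta^{*l}(\tau')$ is an isomorphism whenever $P(\tau')=0$. So $\eta^{*l}\star A'$ is an isomorphism. By naturality, $\mathrm{Det}_x^{*bl}\star f=0$ for every $f:A\to A'[i]$. Now (3) gives $f=0$. ∎

**Lemma 10.** *Let $V\subset\mathcal D$ be a finite-dimensional subspace. Let $T$ be a smooth projective complex variety mapping to the projective space of lines in $V$, by $t\mapsto[L_t]$. Let $x\in U(\mathbb C)$ and $b\ge1$. There is a morphism of tests $P\to\mathrm{Det}_x^{*b}$ with the following properties, for every rank $n$ connection $\tau$ over a field $F$.*

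(i) *Suppose that, at every geometric point $t$ of $T_F$, the operator $L_t$ acts injectively on the sections of $\tau$, with cokernel of dimension less than $nb$. Then $P(\tau)=0$.*

(ii) *Suppose that for some $t\in T(F)$ there is a section $v$ of $\tau$ with $vL_t=0$ and $(v\wedge v\partial\wedge\dots\wedge v\partial^{n-1})(x)\neq0$. Then the morphism is nonzero at $\tau$.*

*If $T$ is a point, then $P$ is holonomic.*

*Proof.* The universal operator gives a complex of left $\mathcal D$-modules over $T$,
$$\mathcal A=[\mathcal D\otimes\mathcal O_T\to\mathcal D\otimes\mathcal O_T(1)],$$
placed in degrees $0$ and $1$. Its value at $(\tau,t)$ is $[\tau\xrightarrow{L_t}\tau]$. Projection to degree $0$, followed by
$$v_1\otimes\dots\otimes v_n\mapsto(v_1\wedge v_2\partial\wedge\dots\wedge v_n\partial^{n-1})(x),$$
defines a morphism $\mathcal A^{*n}\to\mathrm{Det}_x\otimes\mathcal O_T$. Its $b$-th power restricts to a morphism $w$ on $\mathcal S=\operatorname{Sym}^{nb}_{\mathcal O_T}\mathcal A$. Using coherent cohomology on $T$, put
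$$P=R\Gamma(T,\ \omega_T[\dim T]\otimes\mathcal S).$$
Map $P$ to $\mathrm{Det}_x^{*b}$ by $w$ and the trace of Serre duality.

In case (i), each derived fibre of $\mathcal S(\tau)$ is a shift of the $nb$-th exterior power of a space of smaller dimension. So all the fibres vanish, and $\mathcal S(\tau)=0$ because $T_F$ is Noetherian.

In case (ii), the Gysin map of the point $t$ gives a map $\mathcal S(\tau)|_t\to P(\tau)$. Its composite with $P(\tau)\to\mathrm{Det}_x^{*b}(\tau)$ is $w|_t$, which is nonzero on $v^{nb}$. ∎

Now let $K$ be as in Theorem 3, of degree $k$. Let $\mathcal C_1\subset\mathrm{Dmod}(\mathcal B_k)$ be the localizing subcategory generated by the $\sigma_F$-objects. Let $\mathcal C_2$ be generated by the $\tau$-objects with $\tau\in\mathrm{Conn}_m$, $K(\tau)\ne0$ and $\tau\not\simeq\sigma_F$.

**Step 1: $R\mathrm{Hom}(\mathcal C_1,\mathcal C_2)=0$.** Apply Lemma 10 to the single operator $L_\sigma$. The complex $[\tau\xrightarrow{L_\sigma}\tau]$ computes $R\Gamma(\sigma^\vee\otimes\tau)$. Its $H^1$ has bounded dimension on $\mathrm{Conn}_m$, and its $H^0$ vanishes unless $\tau\simeq\sigma_F$.

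For large $b$ we obtain a holonomic test $P_\sigma$ that vanishes at every other member of $\mathrm{Conn}_m$. Its map to $\mathrm{Det}_x^{*b}$ is nonzero at $\sigma$. Lemma 9 applies.

**Step 2: $R\mathrm{Hom}(\mathcal C_2,\mathcal C_1)=0$.** Let $\tau$, over $F$, be one of the connections defining $\mathcal C_2$. Choose a section $v$ that is generically cyclic, and an operator $L$ of order $n$ with $vL=0$. Choose $x\in U(\mathbb C)$ at which the Wronskian of $v$ is nonzero.

We have $L\in V\otimes F$ for a finite-dimensional space $V\subset\mathcal D$ of operators of order at most $n$. Let $T$ be a projective resolution of the Zariski closure of $[L]$ over $\mathbb C$. Then $\tau$ descends to $\mathbb C(T)$, and Lemma 10(ii) applies to $\tau$.

We claim that every $L_t$ acts injectively on $\sigma$. If not, irreducibility of $\sigma$ shows that $L_t$ has order $n$ and defines $\sigma$ generically on $U$. The point $t$ is not the generic point of $T$, because $\tau\not\simeq\sigma_F$.

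Choose a discrete valuation ring $\mathfrak o$ with fraction field $\mathbb C(T)$ dominating the local ring at $t$. The sections $v,\dots,v\partial^{n-1}$ span a $\partial$-stable lattice at the generic point of the special fibre of $U_{\mathfrak o}$. Intersect it with the module of sections of $\tau$ over $U_{\mathbb C(T)}$. The result is a reflexive, hence locally free, module on the regular surface $U_{\mathfrak o}$. It is a connection with generic fibre $\tau$ and special fibre $\sigma_\kappa$. This contradicts the isolation of $\sigma$ and proves the claim.

The cokernels are uniformly bounded. To see this, extend $\sigma$ to a bundle on $\mathbb P^1$, and let $\Gamma_r$ be its space of sections with poles bounded by $rS$. There is a constant $c$ with $\Gamma_rL_t\subset\Gamma_{r+c}$ for all $r$ and $t$. For large $r$, injectivity gives $\dim\Gamma_{r+c}/\Gamma_rL_t=nc|S|$. So the cokernel of $L_t$ has dimension at most $nc|S|$.

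For large $b$, Lemma 10(i) gives $P(\sigma)=0$. Lemma 9 applies.

**Step 3: splitting.** By Steps 1 and 2, the objects $A_1\oplus A_2$ with $A_i\in\mathcal C_i$ form a localizing subcategory. By Theorem 8(a),
$$K\star\delta_E=A_1(E)\oplus A_2(E),\qquad A_i(E)\in\mathcal C_i.$$
We claim that some $A_1(E)$ is nonzero. Otherwise the holonomic test $K'=P_\sigma*K$ kills every $\delta_E$.

Fix an affine smooth chart $Y$ of the target of $K'\star(-)$. The restriction $(K'\star A)|_Y$ depends only on the restriction of $A$ to some quasi-compact open substack of $\mathcal B_0$. Write that substack as $Y'/GL_r$, with $Y'$ a smooth variety and projection $a$.

The functor $A\mapsto(K'\star a_*A)|_Y$ is given by a holonomic kernel on $Y'\times Y$. The $!$-restrictions of this kernel to all slices $\{y'\}\times Y$ vanish, so the kernel is zero. On $Y'/GL_r$, the object $\operatorname{ind}(\lambda^n)$ is a summand of $a_*\operatorname{ind}(a^*\lambda^n)$, because $GL_r$ is reductive. Hence $K'\star\operatorname{ind}(\lambda^n)=0$, and therefore $K'\star B_0=0$.

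But Theorem 8(b) gives $K'\star B_0=B_{\deg K'}\otimes K'(\sigma)\neq0$. This proves the claim.

**Step 4: conclusion.** Choose $E$ with $A_1=A_1(E)\ne0$. Then $\mathsf H(A_1)$ is a nonzero summand of the holonomic complex $\mathsf H(K\star\delta_E)$. So its $!$-restriction $\mathcal F$ to some slice $\{E'\}\times U$, with $E'$ a complex point, is nonzero.

Let $Z\to U^{k+1}$ be the variety of chains of modifications from $E$ to $E'$. By base change, the restriction of $\mathsf H^{k+1}(\delta_E)$ to $\{E'\}\times U^{k+1}$ is a shift of the pushforward of the dualizing D-module of $Z$. It therefore lies in $\mathcal M(U^{k+1})$. Tensoring with $K$, pushing forward to the last factor and taking summands gives $\mathcal F\in\mathcal M(U)$.

Since $A_1\in\mathcal C_1$, the object $\mathcal F$ also lies in the localizing subcategory of $\mathrm{Dmod}(U)$ generated by $\sigma$. Consider the $\mathcal D$-modules that are unions of finite iterated extensions of $\sigma$. They form a Serre subcategory closed under direct sums. So every simple constituent of $\mathcal F$ is $\sigma$. This proves Theorem 3. ∎

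## 6. Proof of Theorem 8

Let $F$ be algebraically closed and $y_1,\dots,y_r\in U(F)$, with $r\ge0$. Let $\mathbb E$ be the universal bundle. On $\mathcal B_{d,F}$ put
$$\mathcal W=\lambda^n\otimes\mathbb E_{y_1}\otimes\dots\otimes\mathbb E_{y_r},\qquad N_d=\operatorname{ind}(\mathcal W).$$
Put $U^\circ=U_F\setminus\{y_i\}$, and let $\mathcal D^\circ$ be its ring of differential operators, with coordinate $x$. In §§6.1–6.3 we work over $F$.

We use two standard properties of induction ([Sa], [DG]). It commutes with schematic pushforward. For $q$ smooth of relative dimension $c$, the object $q^![-c]\operatorname{ind}(\mathcal W)$ is the induced relative de Rham complex $\operatorname{ind}(q^*\mathcal W\otimes\Omega_q^\bullet)[c]$.

### 6.1. One Hecke functor

Let $\mathcal B_d^\circ\subset\mathcal B_d$ be the open locus of bundles $\bigoplus\mathcal O(a_i)$ with $|a_i-a_j|\le1$. It is a variety.

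**Lemma 11.** *The object $N_d$ is a coherent D-module in degree $0$. It has no nonzero local section supported outside $\mathcal B_d^\circ$.*

*Proof.* The stratum of splitting type $(a_i)$ has codimension $\sum_{i,j}\max(a_i-a_j-1,0)$. Its stabilizers have dimension $\sum_{i,j}\max(a_i-a_j-\deg D+1,0)$. Since $\deg D\ge3$, the second number is strictly smaller than the first outside $\mathcal B_d^\circ$.

On a smooth chart $Y$, the zero scheme of $T^*Y\to T^*(Y/\mathcal B_d)$ therefore has the expected dimension, and each of its components meets the preimage of $\mathcal B_d^\circ$. It is a local complete intersection, so it has no embedded components. The associated graded of the induced de Rham complex is its Koszul complex, tensored with a vector bundle. Both assertions follow. ∎

The next computation is a Penrose transform in the sense of [DS]. It is an algebraic form of the oper equation for Hecke operators ([BD], [EFK]).

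**Lemma 12.** *For every $d\in\mathbb Z$ there is an exact sequence*
$$0\to N_d\otimes\mathcal D^\circ\xrightarrow{L_d}N_d\otimes\mathcal D^\circ\xrightarrow{\gamma}\mathsf H(N_{d-1})|_{U^\circ}\to0,$$
*where $L_d=\partial^n+\sum_{i=1}^n h_i^d(x)\partial^{n-i}$ and $h_i^d\in\operatorname{End}(N_d)\otimes\mathcal O(U^\circ)$.*

*Proof.* Let $Q=E/E'$ be the tautological quotient line of $E_x$ on $\mathrm{Hk}$. It is $\mathcal O(1)$ on the fibres of $p$. We have $\lambda(E')=\lambda(E)\otimes Q^{-1}$. The tangent space to the fibre of $q$ is $\operatorname{Hom}(Q,E_x)\otimes T_xU$, and we trivialize $TU$ by the coordinate. Over $U^\circ$ this gives
$$q^*\mathcal W\otimes\Omega_q^j=p^*(\mathcal W\otimes\Lambda^jE_x^\vee)\otimes Q^{j-n}.$$

For $E$ of degree $d$, let $e_E$ be the unique generator of $\det E|_{\mathbb A^1}$ such that $z^de_E$ has value $1$ at $\infty$ in the given trivialization. It trivializes $\det E_x$, and
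$$e_{E'}=(z-x)e_E.\tag{4}$$

Now push the de Rham complex forward along $p$. Only $j=0$ and $j=n$ contribute. Each contributes $\mathcal W\boxtimes\mathcal O$, in total degrees $-1$ and $0$ respectively. Thus $\mathsf H(N_{d-1})|_{U^\circ}$ is the cone of an endomorphism $L$ of $N_d\otimes\mathcal D^\circ$, and $\gamma$ is the map from the term $j=n$.

By Lemma 11, $L$ is determined by its restriction to the variety $\mathcal B_d^\circ$. In particular it is a finite sum $\sum a_j\partial^j$, with $a_j\in\operatorname{End}(N_d)\otimes\mathcal O(U^\circ)$.

Locally on $\mathcal B_d^\circ\times U^\circ$, compute $Rp_*$ by the standard Čech complexes on $\mathbb P^{n-1}$. Choose contractions onto cohomology that are linear over the base. Then $L$ is a composite of $n$ de Rham differentials and of maps linear over the base.

The commutator of the de Rham differential with $x$ is $dx\wedge$, which commutes with $x$. Hence $a_j=0$ for $j>n$. Moreover $a_n$ is, up to sign, the map obtained in the same way from the Koszul complex $(q^*\mathcal W\otimes\Omega_q^\bullet,\,dx\wedge)$. This complex is exact everywhere, because $(q,x)$ is smooth. So $a_n$ is invertible on all of $\mathcal B_d\times U^\circ$. Put $L_d=La_n^{-1}$. It is monic, hence injective. ∎

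Let $V_i\subset\mathcal O(U^\circ)$ be the space of functions with poles bounded by $i(D'+\sum y_j)$.

**Lemma 13.** *We have $h^0_i\in\operatorname{End}(N_0)\otimes V_i$.*

*Proof.* We recover Talalaev's determinant [CT]. Identify $\mathcal B_0^\circ$ with the group $\Gamma=\{g\in GL_n(\mathcal O_D):g(\infty)=1\}$ of trivializations of $\mathcal O^n$. Above it, a point of $\mathrm{Hk}$ is a triple $(g,x,[\xi])$, where $\xi$ is a covector and $E'=\{v:\xi(v(x))=0\}$.

Let $a$ be a rational matrix function that is regular along $D$ and at the $y_j$, and vanishes at $\infty$. Let $\Phi(a)$ be the sum of its left-invariant vector field on $\Gamma$ and the action of the matrices $a(y_j)$ on the factors $\mathbb E_{y_j}$. Then $\Phi$ is a homomorphism of Lie algebras. With $\epsilon_{ij}$ the matrix units, put
$$M_{ij}=\delta_{ij}\,\partial_x+\Phi\Big(\frac{\epsilon_{ij}}{z-x}\Big),\qquad a_i=\sum_j\frac{\xi_j\epsilon_{ij}}{z-x}.$$

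Over the dual numbers, $1+\varepsilon a_i$ identifies the framed bundle $E'$ at $(g,x,\xi)$ with the one at $(g(1-\varepsilon a_i),\,x-\varepsilon\xi_i,\,\xi)$. It acts as the identity on $R\Gamma(\mathbb P^1,E')=\ker\xi$, and hence on $\lambda$. So differentiation of $q^*\mathcal W$ along the fibres of $q$ is given, in the frame used in Lemma 12 and up to sign, by
$$\Theta_i=\xi_i\partial_x+\Phi(a_i)=\sum_jM_{ij}\xi_j.$$
These operators commute, since $[a_i,a_k]=\xi_k\partial_xa_i-\xi_i\partial_xa_k$. The relative de Rham complex is therefore their Koszul complex.

Choose the Čech contractions to act only on the variables $\xi$. Then $L$ is a homogeneous noncommutative polynomial of degree $n$ in the $M_{ij}$, with constant coefficients. For commuting entries, the same Koszul complex on $\mathbb P^{n-1}$ computes the determinant. So $L_0$ is such a polynomial, lifting $\det M$.

The entries $\Phi(\epsilon_{ij}/(z-x))$ have poles in $x$ bounded by $D'+\sum y_j$. Move all the $\partial_x$ to the right. The coefficient of $\partial_x^{n-i}$ is then a sum of products of $c\le i$ such entries, carrying $i-c$ derivatives in total. This gives the bound on $\Gamma$, and Lemma 11 gives it everywhere. ∎

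### 6.2. Several Hecke functors

Let $R=\mathcal O(\bigoplus_iV_i)$, a polynomial ring over $F$. Let $\tau_R$ be the family of connections on $U^\circ$ defined by the universal monic operator of order $n$ whose $i$-th coefficient lies in $V_i$.

**Lemma 14.** *For $d\ge0$, the coefficients of the $h_i^d$ define an action of $R$ on $N_d$. There are $R$-linear, $S_k$-equivariant isomorphisms*
$$\mathsf H^k(N_0)|_{(U^\circ)^k}\simeq N_k\otimes_R\tau_R^{\boxtimes_Rk}.\tag{5}$$

*Proof.* Iterating $\gamma$ gives maps $\gamma_k:N_{d+k}\otimes(\mathcal D^\circ)^{\otimes k}\to\mathsf H^k(N_d)|_{(U^\circ)^k}$. By Lemma 12 and induction, $\gamma_k$ restricts to an isomorphism
$$\bigoplus_{0\le i_1,\dots,i_k<n}N_{d+k}\otimes\partial_1^{i_1}\cdots\partial_k^{i_k}\,\mathcal O((U^\circ)^k)\ \xrightarrow{\ \sim\ }\ \mathsf H^k(N_d)|_{(U^\circ)^k}.\tag{6}$$

We first check that the transposition changes $\gamma_2$ only by a sign. By (6), it suffices to do this where $x_1\ne x_2$. There the two modifications commute. If $p_2$ and $q_2$ are the projections of the iterated correspondence, then $\gamma_2$ is determined by an isomorphism $p_2^*\mathcal W\simeq q_2^*\mathcal W\otimes\Omega^{2n}_{q_2}$. Reversing the order of the modifications changes the identifications of determinant lines and of top forms by constant signs. By (4), it replaces
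$$e_{E'}(x_1)\otimes e_E(x_2)=(x_1-x_2)\,e_E(x_1)\otimes e_E(x_2)$$
by its negative. This proves the assertion. By naturality, $S_k$ acts on $\gamma_k$ through a character.

By construction $\gamma_2L_{d+2}(x_2)=0$. By symmetry, $\gamma_2L_{d+2}(x_1)=0$ as well. So $\gamma_2$ kills
$$[L_{d+2}(x_1),L_{d+2}(x_2)]=\sum_{i,j\ge1}[h_i^{d+2}(x_1),h_j^{d+2}(x_2)]\,\partial_1^{n-i}\partial_2^{n-j}.$$
By (6), all these commutators vanish.

Next, apply $\mathsf H$ to the relation $\gamma L_{d+1}(x_1)=0$, precompose with $\gamma$, and subtract $\gamma_2L_{d+2}(x_1)=0$. The terms of order $n$ in $\partial_1$ cancel. Then (6) gives
$$\mathsf H(h_i^{d+1})\circ\gamma=\gamma\circ h_i^{d+2}.\tag{7}$$
Starting from Lemma 13, this shows inductively that $h_i^d\in\operatorname{End}(N_d)\otimes V_i$ for all $d\ge0$. Thus $R$ acts on $N_d$.

By (7), the map $\gamma_k$ is $R$-linear. It kills every $L_k(x_j)$, so by (6) it induces the isomorphism (5). This isomorphism is equivariant up to a character of $S_k$.

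Suppose that this character were the sign for some $k>n$. Then $(\Lambda^k\delta_x)\star N_0$ would be $N_k\otimes_R\operatorname{Sym}^k(R^n)\neq0$, contradicting (3). So the character is trivial for $k>n$. By restriction it is trivial for all $k$. ∎

### 6.3. Extension across the points $y_j$

For $\chi:R\to F$, put $B_d=N_d\otimes_R^LF$, and let $\tau_\chi$ be the fibre of $\tau_R$ at $\chi$.

**Lemma 15.** *If $B_0\ne0$, then $\tau_\chi$ extends to a connection $\tau\in\mathrm{Conn}_m$ on $U_F$, and $B_0$ is a $\tau$-object.*

*Proof.* Since $\tau_R$ is flat over $R$, (5) gives
$$\mathsf H^k(B_0)|_{(U^\circ)^k}\simeq B_k\boxtimes\tau_\chi^{\boxtimes k}.\tag{8}$$
Each $B_k$ is a Koszul complex. It has coherent cohomology in at most $\dim R+1$ degrees.

Call a D-module on $\mathcal B_k\times U^k$ *relatively coherent* if, on each affine chart $Y$ of $\mathcal B_k$, it is finitely generated over $\mathcal D(Y)\otimes\mathcal O(U^k)$. The cohomology modules of $\mathsf H^k(B_0)$ are relatively coherent. Indeed, after forgetting the connection along $U^k$, the functor $\mathsf H^k$ is a smooth pullback followed by a proper pushforward of D-modules relative to $U^k$.

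A relatively coherent module has no nonzero subquotient that is torsion over $\mathcal O(U^k)$. For such a subquotient is finitely generated, so its annihilator in $\mathcal O(U^k)$ is a nonzero ideal. This ideal is stable under derivations, so it is the unit ideal. Consequently, a relatively coherent module is the minimal extension of its restriction to $(U^\circ)^k$.

Let $\tau$ be the minimal extension of $\tau_\chi$ to $U_F$. By (8),
$$\mathcal H^i(\mathsf HB_0)\simeq\mathcal H^i(B_1)\boxtimes\tau,$$
since neither side has a nonzero submodule or quotient supported at the $y_j$. This module is nonzero for some $i$, because $\mathsf H$ is conservative. Its relative coherence forces $\tau$ to be $\mathcal O$-coherent. So $\tau$ is a connection on $U_F$. By the Newton polygon and the pole bounds defining the $V_i$, its slopes are at most $m-1$.

For every $k$, both $\mathcal H^i(\mathsf H^kB_0)$ and $\mathcal H^i(B_k)\boxtimes\tau^{\boxtimes k}$ are now relatively coherent. The isomorphism given by (8) extends uniquely, and hence equivariantly, to $U^k$. The truncation filtration shows that $B_0$ is a $\tau$-object, with $l=\dim R+1$. ∎

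### 6.4. Proof of Theorem 8(a)

We use the fact that the residue fields generate the quasi-coherent derived category of a Noetherian scheme as a localizing subcategory. This is [N] in the affine case, and the general case follows from a finite affine cover.

Let $i:\operatorname{Spec}\mathbb C\to\mathcal B_0$ be the point $E$. Then $\delta_E=\operatorname{ind}(i_*\mathcal O)\simeq\operatorname{ind}(\lambda^n\otimes i_*\mathcal O)$.

A map $\mathbb E\to E$ compatible with the trivializations over $D$ is automatically an isomorphism. Indeed, its determinant is a nonzero section of a line bundle of degree zero. This also holds in derived families. So $i$ is the derived affine space of such maps, modelled on $R\Gamma(\mathbb P^1,\mathbb E^\vee\otimes E(-D))$. By Serre duality, $i_*\mathcal O$ has an exhaustive increasing filtration with graded pieces
$$\operatorname{Sym}^j\big(R\Gamma(\mathbb P^1,\mathbb E\otimes E^\vee\otimes\omega(D))[1]\big),\qquad j\ge0.$$

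The $j$-th piece is a summand of $R\Gamma((\mathbb P^1)^j,\mathbb E^{\boxtimes j}\otimes\mathcal G)$, for a shifted vector bundle $\mathcal G$ on $(\mathbb P^1)^j$. Now generate $\mathcal G$ by residue fields. Each residue field is a summand of its algebraic closure, and $\mathbb E_s$ is trivial for $s\in S$. So $\delta_E$ lies in the localizing subcategory generated by the objects $N_0$, for varying $F$ and $y_1,\dots,y_r$.

Apply the same generation statement to $\operatorname{Spec}R$. It shows that each $N_0$ lies in the localizing subcategory generated by the objects $N_0\otimes^L_RF'$, for geometric points $R\to F'$. By Lemma 15, applied over $F'$, each of these is zero or a $\tau$-object with $\tau\in\mathrm{Conn}_m$. ∎

### 6.5. Proof of Theorem 8(b)

Take $F=\mathbb C$ and $r=0$, and let $\chi$ be the point given by $L_\sigma$. Then (8) holds on all of $U^k$. Since $\mathsf H$ is conservative, it remains to prove that $B_0\ne0$.

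Let $c_\nu$ be the coefficients of the $h_i^0$ in bases of the $V_i$, and put $\mathcal U=U(\operatorname{Lie}\Gamma)$. By the proof of Lemma 13, the restriction of $c_\nu$ to $\Gamma$ lies in $\mathcal U$, and has order at most $i$ when it comes from $h_i^0$. Expanding $1/(z-x)$ along $D$ identifies $(\operatorname{Lie}\Gamma)^*$ with $\mathfrak{gl}_n\otimes H^0(\mathcal O(D'))$. The symbols of the $c_\nu$ are then the components of the characteristic polynomial map
$$\mathrm{ch}:\ \mathfrak{gl}_n\otimes H^0(\mathcal O(D'))\to\bigoplus_{i=1}^nH^0(\mathcal O(iD')).$$

This map is smooth at some point of its zero fibre. Indeed, $\deg D'$ is even. Choose sections $a,b$ of a square root of $\mathcal O(D')$ with no common zero. Let $\varphi$ be the image of
$$\begin{pmatrix}ab&-a^2\\b^2&-ab\end{pmatrix}$$
in the irreducible $n$-dimensional representation of $\mathfrak{sl}_2$. It is regular nilpotent at every point of $\mathbb P^1$.

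The differential of the characteristic polynomial at $\varphi$ is therefore a surjection of bundles $\mathfrak{gl}_n\otimes\mathcal O(D')\to\bigoplus\mathcal O(iD')$. Its kernel is the image of $\mathfrak{gl}_n\otimes\mathcal O$ under $\operatorname{ad}\varphi$. This kernel is globally generated, so its $H^1$ vanishes. Hence $d\,\mathrm{ch}_\varphi$ is surjective.

Filter the Koszul complex of the commuting elements $c_\nu-\chi(c_\nu)$ on $\mathcal U$ by order. Its associated graded is the Koszul complex of $\mathrm{ch}$. Localize the resulting spectral sequence of $\operatorname{gr}\mathcal U$-modules at $\varphi$. Its first page is nonzero and concentrated in cohomological degree $0$, so it degenerates. Therefore
$$\mathcal U\Big/\sum_\nu(c_\nu-\chi(c_\nu))\,\mathcal U\ne0.$$
The ring of differential operators on $\Gamma$ is free over $\mathcal U$, so $\mathcal H^0(B_0)|_\Gamma\ne0$. This completes the proof of Theorem 8, and with it the proofs of Theorems 3 and 1. ∎
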